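\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\Sx}{\mathbf{S}_x}
\newcommand{\ball}{\mathbb{B}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[The Critical Rate for Mutually Catalytic Branching]{The Critical Rate for Mutually Catalytic Branching in the Plane and the Scaling Limit of the Infinite Rate Model}
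\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mutually catalytic branching in the plane is known to exist when the branching rate $\gamma$ is small compared with the diffusion constant $\sigma^2$.

Here we show that, for nontrivial initial states of finite energy, it exists if and only if $\gamma\leq 8\sigma^2$. In dimensions three and higher it exists for no positive rate. Under diffusive rescaling, the model on $\Z^2$ with any rate $\gamma\in(0,\infty]$ converges to the planar process with rate $\min(\gamma,8\sigma^2)$. In particular, the jump-type model with infinite branching rate has a continuous scaling limit, namely the planar process at its critical rate.
\end{abstract}
\maketitle

\section{Introduction and Main Results}
\subsection{Mutually catalytic branching in continuous space}
The model of Dawson and Perkins \cite{DP} describes two migrating populations, each of which branches at a rate proportional to the local mass of the other. On $\Z^d$ it is the nonnegative solution of
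\begin{equation}\label{sde}
dX^i_t(x)=\tfrac12\Delta X^i_t(x)\,dt+\sqrt{\gamma X^1_t(x)X^2_t(x)}\,dW^i_t(x),\qquad x\in\Z^d,\ i=1,2.
\end{equation}
Here $\Delta f(x)=\sum_{|y-x|=1}(f(y)-f(x))$, and the $W^i(x)$ are independent Brownian motions. We call the solution MCB($\gamma$). It is unique in law by the self-duality of Mytnik \cite{Myt}. On the real line, the corresponding pair of stochastic heat equations was also solved in \cite{DP}.

If space is rescaled by $N$ and time by $N^2$, the rate $\gamma$ becomes $N^{2-d}\gamma$. Thus the plane is the critical case. There, Dawson, Etheridge, Fleischmann, Mytnik, Perkins and Xiong \cite{DEF1,DEF2} constructed a measure-valued scaling limit, and uniqueness under an integrability condition was proved in \cite{DFM}. The construction rests on fourth moment estimates and requires $\gamma$ to be sufficiently small. This leaves three questions which, to our knowledge, have not been answered.
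\begin{itemize}
\item[(a)] For which rates does the planar process exist?
\item[(b)] What is the scaling limit of \eqref{sde} on $\Z^2$ when $\gamma$ is large?
\item[(c)] Is there a mutually catalytic branching process in $\R^d$ for $d\geq3$?
\end{itemize}
The noise in \eqref{sde} is not weakened as the mesh tends to zero. In this respect the model differs from the two-dimensional stochastic heat equations of \cite{CSZ,DG}, whose coupling constant vanishes logarithmically.

\subsection{The infinite rate renormalization}
Klenke and Mytnik \cite{KM} showed that MCB($\gamma$) has a limit MCB($\infty$) as $\gamma\to\infty$. This is a jump-type process whose coordinates take values in $E=[0,\infty)^2\setminus(0,\infty)^2$. It has moments of every order $p<2$, but no second moments.

D\"oring, Klenke and Mytnik \cite{DKM} found that a finite rate reappears when MCB($\infty$) is viewed on a large scale. On the complete graph with $N$ sites and on the time scale $N/\log N$, the average masses converge to the mutually catalytic diffusion with rate $8/\pi$. For finite rates, the finite system scheme is due to Cox, Dawson and Greven \cite{CDG}. Question (b) with $\gamma=\infty$ asks whether a finite rate also emerges in a limit that retains the spatial structure. For negatively correlated noises on the real line, an infinite rate continuum limit was constructed in \cite{BHO}.

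\subsection{The martingale problem}
Let $\CM$ be the space of finite measures on $\R^d$ with the weak topology. We write $P_t$ and $\hk_t$ for the semigroup and the kernel generated by $\frac12\Delta$, on $\R^d$ or on $\Z^2$ according to the context. For a pair $X=(X^1,X^2)$ put
$$\bar X_t=X^1_t+X^2_t,\qquad \Pi^X_s(t,x)=P_{t-s}X^1_s(x)\,P_{t-s}X^2_s(x),\qquad m^X(t,x)=\Pi^X_0(t,x).$$
We drop the superscript when only one process is involved. Initial states are deterministic.

\begin{definition}\label{D1}
A \emph{conformal pair} is a continuous adapted $\CM^2$-valued process $X$, together with a random measure $\Lambda$ on $(0,\infty)\times\R^d$, such that the following holds. The process $\Lambda_t=\Lambda((0,t]\times\cdot)$ is continuous, adapted and $\CM$-valued. For $\phi,\phi'\in C_b^\infty$, the processes
$$M^i_t(\phi)=\langle X^i_t,\phi\rangle-\langle X^i_0,\phi\rangle-\int_0^t\langle X^i_s,\tfrac12\Delta\phi\rangle\,ds$$
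are local martingales with $\langle M^i(\phi),M^j(\phi')\rangle_t=\1_{\{i=j\}}\langle\Lambda_t,\phi\phi'\rangle$.
\end{definition}

As in \cite{DEF1}, the \emph{collision local time} of $X$, if it exists, is the continuous $\CM$-valued process $L$ with
$$\langle L_t,\phi\rangle=\lim_{\delta\downarrow0}\frac1\delta\int_0^t\int_0^\delta\langle\Pi_s(s+r,\cdot),\phi\rangle\,dr\,ds\quad\text{in probability},\qquad t>0,\ \phi\in C_c(\R^d).$$
A solution of the martingale problem $(\mathrm{MP})_\gamma$ is a conformal pair for which $L$ exists and $\Lambda_t=\gamma L_t$. This is the martingale problem of \cite{DEF1}, except that we assume no integrability.

We say that a conformal pair \emph{has rate} $\gamma$ if
\begin{equation}\label{rate}
\E[\Lambda(w)\mid\CF_s]=\gamma\iint w(t,x)\,\Pi_s(t,x)\,dx\,dt,\qquad s\geq0,\ w\in C_c^+((s,\infty)\times\R^d).
\end{equation}
It has \emph{rate at most} $\gamma$ if \eqref{rate} holds with $\leq$. In the plane, $X_0$ has \emph{finite energy} if
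$$\iint\log^+\frac1{|x-y|}\,X^1_0(dx)X^2_0(dy)<\infty.$$
For such initial states, \eqref{rate} implies $(\mathrm{MP})_\gamma$ with square integrable martingales; see Lemma~\ref{Lclt}.

\subsection{Our Results}
The first theorem answers (a) and (c).

\begin{thm}\label{T1}
Let $X^1_0,X^2_0$ be nonzero finite measures on $\R^d$, and let $\gamma\in(0,\infty)$.
\begin{itemize}
\item[(i)] If $d=2$, $\gamma\leq8$ and $X_0$ has finite energy, then $(\mathrm{MP})_\gamma$ has a Markov solution.
\item[(ii)] If $d=2$ and $\gamma>8$, or if $d\geq3$, then $(\mathrm{MP})_\gamma$ has no solution.
\end{itemize}
\end{thm}

For the generator $\frac{\sigma^2}2\Delta$, a time change turns the critical rate into $8\sigma^2$.

We turn to (b). Let $X^{(N)}$ be MCB($\gamma_N$) on $\Z^2$, where $\gamma_N\in(0,\infty]$. If $\gamma_N=\infty$, the initial state is $E$-valued. Define
$$X^{N,i}_t=N^{-2}\sum_{x\in\Z^2}X^{(N),i}_{N^2t}(x)\,\delta_{x/N},$$
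and assume that
\begin{equation}\label{init}
X^N_0\to X_0\ \text{ in }\CM^2,\qquad \sup_N\iint\log^+\frac1{|x-y|+1/N}\,X^{N,1}_0(dx)X^{N,2}_0(dy)<\infty.
\end{equation}
Every $X_0$ of finite energy has $E$-valued approximations of this kind: in each square of side $2/N$, move the masses of the two types to two different lattice points.

\begin{thm}\label{T2}
Assume \eqref{init} and $\gamma_N\to\gamma\in(0,\infty]$. Put
$$\gamma^*=\min(\gamma,8).$$
Then $X^N$ converges weakly, in the Skorokhod space of $\CM^2$-valued paths, to a continuous Markov process whose law depends only on $X_0$ and $\gamma^*$. The limit is a conformal pair with rate $\gamma^*$, and it solves $(\mathrm{MP})_{\gamma^*}$.
\end{thm}

Thus all the models with $8\leq\gamma\leq\infty$ have the same scaling limit. This cannot be seen from second moments, since the variances of MCB($\gamma$) are exactly proportional to $\gamma$.

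Theorems~\ref{T1} and~\ref{T2} are derived from the next two results. The first provides the dual processes used throughout.

\begin{thm}\label{T3}
Let $0<\gamma<8$, and let $\phi=(\phi^1,\phi^2)$ be nonnegative, smooth and compactly supported. The rescaled $\mathrm{MCB}(\gamma)$ processes with initial states $\phi(\cdot/N)$ converge weakly to a conformal pair $Y$ with rate $\gamma$ and $Y_0=\phi$.

Let $b\in(\gamma/16,1/2)$, let $\eta>0$ be small enough, and put $p=2+\eta$, $q=p/2$. Then, for every $T>0$,
\begin{equation}\label{reg}
\E\big[\langle\bar Y_t,1\rangle^p\big]\leq C,\qquad
\E\big[\|P_r\bar Y_t\|_p^p\big]\leq Cr^{-b\eta},\qquad
\E\big[\Lambda^Y(g)^q\big]^{1/q}\leq C\int_0^T\|g(s,\cdot)\|_q\,ds
\end{equation}
for $t,r\leq T$ and all lower semicontinuous $g\geq0$ on $(0,T)\times\R^2$. Any conformal pair with rate $\gamma$ and initial state $\phi$ that satisfies \eqref{reg} has the law of $Y$.
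\end{thm}

The second result makes no assumption on how the noise depends on the state.

\begin{thm}\label{T4}
Every conformal pair in $\R^2$ has rate at most $8$. Every conformal pair in $\R^d$, $d\geq3$, has $\Lambda=0$.
\end{thm}

We do not prove that $(\mathrm{MP})_\gamma$ alone, without further conditions, determines the law of its solution.

\subsection{Outline}
The proof has three steps:
\begin{itemize}
\item[(i)] For $\gamma<8$, bound a moment of order $2+\eta$ uniformly in the mesh, by raising $\gamma$ in increments that do not depend on $\eta$.
\item[(ii)] Test an arbitrary conformal pair against the processes from (i), and deduce that its rate is at most $8$.
\item[(iii)] Compare a lattice model of any rate with those of a rate slightly below $\gamma^*$.
\end{itemize}
The main tool is the self-duality of \cite{Myt}, applied to two processes with different rates. In the continuum we smooth it with the heat kernel, as in \cite{DFM}. The use of moments of order close to $2$ is suggested by \cite{DKM}, and the link between moments and Brownian motion in a cone goes back to \cite{DP,BDE}. The truncation in Lemma~\ref{Lbar} is modelled on the removal of thick points in Gaussian multiplicative chaos \cite{Ber}.

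Section~\ref{S2} starts with heuristics and then proves Theorem~\ref{T3}. Theorem~\ref{T4} is proved in Section~\ref{S3}, and Theorems~\ref{T1} and~\ref{T2} in Section~\ref{S4}. The appendix collects facts on martingales in the quadrant and on the lattice heat kernel.

\medskip
\textbf{Notation.} The values of the constants $c,C\in(0,\infty)$ may change between occurrences. The total mass of the process under consideration is $\Sigma_t$. The closed ball of radius $r$ around $x$ is $\ball(x,r)$.

\section{Proof of Theorem~\ref{T3}}\label{S2}
\subsection{Heuristics}
This subsection explains the number $8$. It is not used in the proofs.

As $r$ decreases, $(U,V)=P_rX_{t-r}(x)$ is a time-changed Brownian motion in the quadrant. The mean of its clock is about $\frac{\gamma}{4\pi}m(t,x)\log(1/r)$. Let $R=|(U,V)|$. Up to a term of order $UV$, the function $UV\log R$ has constant Laplacian $\pi/2$. Therefore
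$$\E[UV\log R]\approx\frac\gamma{16}\,m(t,x)\log(1/r).$$
So the density at distance $\sqrt r$ from a typical collision point is about $r^{-\gamma/16}$. The self-duality pairs two independent copies of the process at a common collision point. The ball of radius $\sqrt r$ contributes $r\cdot r^{-\gamma/16}\cdot r^{-\gamma/16}$ to this pairing, which tends to zero exactly when $\gamma<8$.

The same number appears if one adapts the variance computation of \cite{DKM} to MCB($\infty$) on $\Z^2$. Let $k=\log N^2$. Opposite types meet at a rate $4\pi/k$ times the product of their densities, and the jump measure has the tail $\frac4\pi y^{-3}dy$. The relevant jumps lie between the local density $e^{k\gamma^*/16}$ and the macroscopic mass $e^k$. This gives $\gamma^*=\frac{4\pi}k\cdot\frac4\pi\,(k-k\gamma^*/16)$, that is, $\gamma^*=8$.

\subsection{Martingale Setup}\label{S2.2}
For $\gamma<\infty$, MCB($\gamma$) satisfies the lattice version of Definition~\ref{D1} with $\Lambda(dt,\{x\})=\gamma X^1_t(x)X^2_t(x)\,dt$. In both settings, for a test function $g\geq0$,
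\begin{equation}\label{UV}
(U_s,V_s)=\big(\langle X^1_s,P_{t-s}g\rangle,\langle X^2_s,P_{t-s}g\rangle\big),\qquad s\leq t,
\end{equation}
is a local martingale in the quadrant with $\langle U,V\rangle=0$ and
$$\langle U\rangle_s=\langle V\rangle_s=\int_0^s\!\!\int(P_{t-u}g(y))^2\,\Lambda(du,dy).$$
Hence Lemma~\ref{LA} applies to it.

To \emph{switch off at mass $K$} means to let $X$ follow the heat flow, and to set $\Lambda$ to zero, after the first time at which $\Sigma=K$. The result is a conformal pair with $\Sigma\leq K$ and $\E[\Lambda((0,\infty)\times\R^d)]\leq K^2$.

On the lattice we use initial states that are summable or bounded. In the first case $\Sigma_t$ has moments of all orders. In the second case so does $\bar X_t(x)$, uniformly in $x$. These bounds follow from the Burkholder--Davis--Gundy (BDG) and Gronwall inequalities, and they are locally uniform in $t$ and $\gamma$. In particular, $\Pi_s(t,x)$ is a martingale in $s$, and $\E[X^1_t(x)X^2_t(x)]=m(t,x)$.

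Up to signs, the following pairing is the one in \cite{Myt}:
$$X\circ Y=\langle X^1+X^2,Y^1+Y^2\rangle+i\langle X^1-X^2,Y^1-Y^2\rangle.$$
It takes values in the cone $\mathcal C=\{z:|\Im z|\leq\Re z\}$. For fixed $y$, the complex bracket of $X_s\circ y$ is $8\int y^1y^2\,d\Lambda$.

\begin{lemma}\label{Ldual}
Let $X$ and $Y$ be independent lattice processes with rates $\gamma,\gamma'\in[0,\infty)$, one with a summable and the other with a bounded initial state. Let $f$ be one of $e^{-z}$, $(1+z)^p$ with $p>0$, or $z^p$ with $p\geq2$. Then
$$\E f(X_t\circ Y_0)-\E f(X_0\circ Y_t)=4(\gamma-\gamma')\int_0^t\E\big[f''(X_s\circ Y_{t-s})\,\langle X^1_sX^2_s,Y^1_{t-s}Y^2_{t-s}\rangle\big]\,ds.$$
\end{lemma}
\begin{proof}
By It\^o's formula, the derivative of $\E f(X_s\circ Y_u)$ in $s$ is
$$\E\big[f'(X_s\circ Y_u)\,(\tfrac12\Delta X_s\circ Y_u)\big]+4\gamma\,\E\big[f''(X_s\circ Y_u)\langle X^1_sX^2_s,Y^1_uY^2_u\rangle\big].$$
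Since $\Delta$ is symmetric, the derivative in $u$ is the same expression with $\gamma'$ in place of $\gamma$. Both are continuous by the moment bounds above. Now integrate along $s+u=t$.
\end{proof}

The case $\gamma=\gamma'$ is the self-duality.

\subsection{Moment Estimates}
In this subsection we work on $\Z^2$. Fix $\gamma_0\in(0,8)$ and
$$\gamma_0/16<b<\beta<1/2.$$
All rates lie in $[0,\gamma_0]$. We put $p=2+\eta$ and $q=p/2$, where $0<\eta\leq\frac12-\beta$. \emph{Until the end of the proof of Proposition~\ref{Pkey}, constants do not depend on $\eta$ or on the rates.}

For $r\geq1$, let $\psi_r$ be the probability vector proportional to $(1+|x|^2/r)^{-2}$. The process started from the constant $(\frac12,\frac12)$ is called \emph{flat}. Define
$$\CE^\gamma_p(r,t)=\E[\Sigma_t^p]\quad\text{for MCB($\gamma$) started from }(\psi_r/2,\psi_r/2).$$
This is increasing in $t$. By self-duality it equals $\E[\langle\bar Y_t,\psi_r\rangle^p]$ for the flat process $Y$. For any bounded $X_0$, self-duality and Young's convolution inequality give
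\begin{equation}\label{young}
\begin{aligned}
\sup_x\E\big[\langle\bar X_t,\psi_r(\cdot-x)\rangle^p\big]&\leq3\|\bar X_0\|_\infty^p\,\CE^\gamma_p(r,t),\\
\sum_x\E\big[\langle\bar X_t,\psi_r(\cdot-x)\rangle^p\big]&\leq3\|\bar X_0\|_p^p\,\CE^\gamma_p(r,t).
\end{aligned}
\end{equation}
The second moment $\CE^\gamma_2(r,t)=1+\frac\gamma2\int_0^t\|P_s\psi_r\|_2^2\,ds$ is increasing in $\gamma$, and it is bounded for $t\leq3r$. Our main estimate is the following.

\begin{proposition}\label{Pkey}
For all sufficiently small $\eta$, all $\gamma\leq\gamma_0$ and all $t\geq1$,
\begin{equation}\label{G}
\CE^\gamma_p(r,8t)\leq\frac C\eta\Big(\frac tr\Big)^{b\eta},\qquad1\leq r\leq t.
\end{equation}
\end{proposition}

The proof is a bootstrap on the quantity
$$\kappa^\gamma(T)=\sup_{1\leq t\leq T}\big(\CE^\gamma_p(t,2t)-\CE^\gamma_2(t,2t)\big).$$
We first show that \eqref{G} holds as long as $\kappa^\gamma$ is small. We then show that \eqref{G} controls the growth of $\kappa^\gamma$ in $\gamma$.

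\begin{lemma}\label{Lgrowth}
There are $\kappa_0,\eta_0>0$ such that, if $\eta\leq\eta_0$ and $\kappa^\gamma(T)\leq\kappa_0$, then \eqref{G} holds for $1\leq t\leq T$, with $C$ independent of $T$.
\end{lemma}
\begin{proof}
Choose $\delta>0$ and $\gamma_1,\gamma_2$ with $\gamma_0e^{2\delta}<\gamma_1<\gamma_2<16be^{-\delta}$. We take $\kappa_0\leq1$ and $\eta_0$ small in terms of these numbers. Let $t\in[1,T]$.

\smallskip
\textbf{Step 1: collisions in a box.}
Let $Y$ be flat with rate $\gamma$, and consider the martingales
$$\xi^y_s=\langle\bar Y_s,P_{2t-s}\psi_t(\cdot-y)\rangle,\qquad s\leq2t.$$
Write $\xi=\xi^0$ and $\xi^*=\sup_s\xi_s$. By assumption, $\E[\xi_{2t}^p-\xi_{2t}^2]\leq\kappa_0$. In particular $\|\xi^*\|_p\leq C$. Let $D=\ball(0,\sqrt t)\cap\Z^2$. For an interval $J\subset[0,2t]$ of length $t$, put
$$A_J=\frac{4\gamma}{t|D|}\int_J\sum_{z\in D}Y^1_s(z)Y^2_s(z)\,ds.$$
Then $\E A_J=\gamma$. By \eqref{K1}, the increments of this integral are at most $C\,d\langle\xi\rangle$. We claim that
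\begin{equation}\label{RH}
\|A_J\|_q\leq\gamma_1.
\end{equation}
Let $\lambda=e^{\delta/\eta}$. Split $A_J=A'+A''$ into the parts before and after $\xi$ first reaches $2\lambda$. By BDG, $\|A'\|_2\leq C\lambda^2$. Interpolation between $L^1$ and $L^2$ gives
$$\|A'\|_q\leq\gamma_0^{1-\eta/q}(C\lambda^2)^{\eta/q},$$
and the right side tends to $\gamma_0e^{2\delta}$ as $\eta\to0$. By BDG and Doob's inequality,
$$\E[(A'')^q]\leq C\,\E[(\xi^*)^p;\xi^*\geq2\lambda]\leq C\,\E[(\xi_{2t}-\lambda)_+^p]\leq\frac{C(\kappa_0+\eta)}{1-e^{-\delta}}.$$
The last step uses $x^p-x^2\geq(1-e^{-\delta})x^p$ for $x\geq\lambda$, and $x^p-x^2\geq-\eta$ for all $x\geq0$. This proves \eqref{RH}.

\smallskip
\textbf{Step 2: arbitrary initial states.}
We show that, for every summable $X_0$,
\begin{equation}\label{onestep}
\E[\Sigma_t^p]\leq\Sigma_0^p+2\gamma_2\Sigma_0^\eta\int_0^{2t}(t/v)^\eta\,\langle X^1_0,P_{2v}X^2_0\rangle\,dv.
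\end{equation}
Apply self-duality, and then Lemma~\ref{Ldual} with the rates $0$ and $\gamma$. This gives
$$\E[\Sigma_u^p]=\Sigma_0^p+4\gamma p(p-1)\int_0^u\sum_xm^X(v,x)\,\E\big[(P_vX_0\circ Y_{u-v})^\eta\,Y^1_{u-v}(x)Y^2_{u-v}(x)\big]\,dv.$$
The left side increases in $u$, so its average over $u\in[t,2t]$ bounds $\E[\Sigma^p_t]$. For fixed $v$, the time $s=u-v$ then runs through a subset of an interval $J$ as in Step 1.

Since $Y$ is translation invariant in law, we may shift $x$ to any $z\in D$ and average over $z$. By \eqref{K1} and \eqref{K2}, the shifted pairing has modulus at most
$$\sqrt2\sum_y\bar X_0(y)P_v\bar Y_s(y-x+z)\leq\frac{Ct}v\,\Xi,\qquad\Xi=\sum_y\bar X_0(y)\sup_{s\leq 2t}\xi^{y-x}_s.$$
Minkowski's inequality gives $\|\Xi\|_p\leq C\Sigma_0$. As $\eta/p+1/q=1$, H\"older's inequality and \eqref{RH} yield
$$\frac{4\gamma}t\int_J\E\big[|P_vX_0\circ Y_s|^\eta\,Y^1_s(x)Y^2_s(x)\big]ds\leq\Big(\frac{Ct}v\Big)^\eta\E[\Xi^\eta A_J]\leq\Big(\frac{Ct\Sigma_0}v\Big)^\eta\gamma_1.$$
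For small $\eta$ we have $p(p-1)C^\eta\gamma_1\leq2\gamma_2$, and \eqref{onestep} follows.

\smallskip
\textbf{Step 3: iteration.}
Start $X$ from $(\psi_r/2,\psi_r/2)$. Let $U,V$ be the total masses of the two types, and put $\hat\CE(u)=\CE^\gamma_p(r,u)+4/(\pi\eta)$. By Lemma~\ref{LA}(c),
\begin{equation}\label{small}
\E[U_sV_s\Sigma_s^\eta]\leq2^{\eta/2}\,\frac{\pi\eta}8\,\hat\CE(s).
\end{equation}
Let $0<h\leq t$ and $u\geq h$. Apply \eqref{onestep} at time $s$ by the Markov property, and average over $s\in[u-h,u]$:
$$\hat\CE(u+t-h)\leq\hat\CE(u)+2\gamma_2\int_0^{2t}\Big(\frac tv\Big)^\eta\theta(v)\,dv,\qquad
\theta(v)=\frac1h\int_{u-h}^u\E\big[\Sigma_s^\eta\langle X^1_s,P_{2v}X^2_s\rangle\big]ds.$$
For $v\geq h$ we use $\langle X^1_s,P_{2v}X^2_s\rangle\leq\hk_{2v}(0)U_sV_s$, together with \eqref{small} and
$$\int_h^{2t}\hk_{2v}(0)\,dv\leq\frac1{4\pi}\log\frac th+C.$$
For $v<h$, put $I_s=\int_{u-h}^s\langle X^1_{s'},P_{2v}X^2_{s'}\rangle\,ds'$. Then
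$$\E[I_u-I_s\mid\CF_s]=\int_0^{u-s}\langle X^1_s,P_{2v+2s'}X^2_s\rangle\,ds'\leq C\log(2h/v)\,\E[U_uV_u\mid\CF_s].$$
Let $H_s=\sup_{s'\leq s}\Sigma_{s'}^\eta$. Integration by parts gives
$$h\theta(v)\leq\E\Big[H_{u-h}I_u+\int_{u-h}^u(I_u-I_s)\,dH_s\Big]\leq C\log(2h/v)\,\E[U_uV_uH_u].$$
The last expectation is at most $C\eta\hat\CE(u)$ by Lemma~\ref{LA}(d) and \eqref{small}. Altogether,
\begin{equation}\label{iter}
\hat\CE(u+t-h)\leq\hat\CE(u)\Big[1+\eta\Big(\frac th\Big)^\eta\Big(\frac{2^{\eta/2}\gamma_2}{16}\log\frac th+C\Big)\Big].
\end{equation}
If $t/h\leq e^{\delta/\eta}$ and $\eta$ is small, the bracket is at most $e^{b\delta}$.

We start from $\hat\CE(r)\leq C/\eta$. Apply \eqref{iter} with $u=h$ along the times $re^{j\delta/\eta}\wedge t$, $j\geq0$. This gives $\hat\CE(t)\leq C\eta^{-1}(t/r)^{b\eta}$. Fourteen further steps with $h=t/2$ give \eqref{G}.
\end{proof}

Next we truncate the density near a collision point. Fix $t\geq1$, $s\leq3t$ and $x\in\Z^2$. For $u\leq s$ define
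$$B_u=1\vee\sup_{s-u\leq r\leq s}\Big(\frac{1+r}{4t}\Big)^\beta P_r\bar X_{s-r}(x).$$
This process is continuous, adapted and increasing. Let $\vartheta\in[0,1)$, and apply It\^o's formula to $\Pi_u(s,x)\,P_{s-u}\bar X_u(y)\,B_u^{\vartheta-1}$. The term coming from $dB$ is nonpositive. With $r=s-u$, the remaining drift is
$$B_u^{\vartheta-1}P_r\bar X_u(x)\sum_z\hk_r(x-z)\hk_r(y-z)\,\gamma X^1_u(z)X^2_u(z).$$
By the definition of $B$, we obtain
\begin{equation}\label{trunc}
\E\big[X^1_s(x)X^2_s(x)B_s^{\vartheta-1}\bar X_s(y)\big]\leq m(s,x)P_s\bar X_0(y)+F^\vartheta_{s,x}(y),
\end{equation}
where
$$F^\vartheta_{s,x}(y)=\gamma\int_0^s\Big(\frac{4t}{1+r}\Big)^\beta\sum_z\hk_r(x-z)\hk_r(y-z)\,\E\big[(P_r\bar X_{s-r}(x))^\vartheta X^1_{s-r}(z)X^2_{s-r}(z)\big]dr.$$
We also put
$$\alpha(s,x)=\E[X^1_s(x)X^2_s(x)B_s^\eta],\qquad\|F\|_{(t)}=t^{-1}\|F\|_1+t^{-1/2}\|F\|_2.$$

\begin{lemma}\label{Lbar}
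Suppose that \eqref{G} holds for the given $\gamma$ and $t$. Assume either that $\bar X_0\leq K$ and $\Sx=\sup_x$, or that $\bar X_0\leq Kt\psi_t$ and $\Sx=t^{-1}\sum_x$. Then, with constants depending on $K$,
$$\sup_{s\leq3t}\Sx\,\alpha(s,x)\leq C,\qquad\Sx\,\frac1t\int_0^{3t}\|F^\eta_{s,x}\|_{(t)}\,ds\leq\frac C\eta.$$
\end{lemma}
\begin{proof}
In both cases, \eqref{young} and \eqref{G} give
\begin{equation}\label{Smom}
\Sx\,\E\big[\langle\bar X_u,\psi_\rho(\cdot-x)\rangle^p\big]\leq\frac C\eta\Big(\frac t\rho\Big)^{b\eta},\qquad1\leq\rho\leq t,\ u\leq8t.
\end{equation}
Split $r\in[0,s]$ into the blocks $e^{-(j+1)/\eta}<(1+r)/(4t)\leq e^{-j/\eta}$, $j\geq0$. Let $r_j$ be the infimum of block $j$, if this block is nonempty. By the martingale property of $\Pi$ and Lemma~\ref{LA}(c),(d),
\begin{align*}
\alpha(s,x)&\leq m(s,x)+\sum_je^{-\beta j}\,\E\Big[\Pi_{s-r_j}(s,x)\sup_{r\geq r_j}(P_r\bar X_{s-r}(x))^\eta\Big]\\
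&\leq m(s,x)+C\sum_je^{-\beta j}\Big((P_s\bar X_0(x))^p+\eta\,\E\big[(P_{r_j}\bar X_{s-r_j}(x))^p\big]\Big).
\end{align*}
Use \eqref{K2} and \eqref{Smom} with $\rho=(1+r_j)\wedge t$. This gives $\Sx\alpha\leq C\sum_{j\geq0}e^{-(\beta-b)j}\leq C$.

For the second bound, note that $\|\hk_r\|_{(t)}\leq C(t(1+r))^{-1/2}$. Hence
\begin{equation}\label{Fint}
\frac1t\int_0^{3t}\|F^\eta_{s,x}\|_{(t)}\,ds\leq\frac Ct\int_0^{3t}\Big(\frac t{1+r}\Big)^{\beta+1/2}n(r,x)\,dr,
\end{equation}
where
$$n(r,x)=\frac\gamma t\int_0^{3t}\E\big[(P_r\bar X_u(x))^\eta\,P_r(X^1_uX^2_u)(x)\big]\,du.$$
Let $\rho=(1+r)\wedge t$, and cover $[0,3t]$ by at most $4t/\rho$ intervals $[v-\rho,v]\subset[0,4t]$. On each of them consider the martingale $\xi_u=\langle\bar X_u,P_{v-u}\psi_\rho(\cdot-x)\rangle$. By \eqref{K1}--\eqref{K3},
$$P_r\bar X_u(x)\leq C\xi_u,\qquad\gamma P_r(X^1_uX^2_u)(x)\,du\leq C\rho\,d\langle\xi\rangle_u.$$
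It\^o's formula gives $\E\int\xi^\eta\,d\langle\xi\rangle\leq\E[\xi_v^p]$. So $\Sx n(r,x)\leq C\eta^{-1}(t/\rho)^{b\eta}$ by \eqref{Smom}. The exponent $\beta+\frac12+b\eta$ stays below $1$, uniformly in $\eta$, so \eqref{Fint} gives the claim.
\end{proof}

The last step is the place where $\gamma_0<8$ is needed.

\begin{lemma}\label{Lincr}
There is a constant $C_1$ such that, if $\gamma'\leq\gamma$ and \eqref{G} holds at $t$ for both rates, then
$$\frac1t\int_{2t}^{3t}\big(\CE^\gamma_p(t,u)-\CE^{\gamma'}_p(t,u)\big)\,du\leq C_1(\gamma-\gamma').$$
\end{lemma}
\begin{proof}
Let $X$ be flat with rate $\gamma$. Let $Y$ be independent of $X$, with rate $\gamma'$ and $Y_0=(t\psi_t/2,t\psi_t/2)$. Constant multiples of solutions of \eqref{sde} are solutions. So, by Lemma~\ref{Ldual}, the left side is at most
\begin{equation}\label{double}
\frac{C(\gamma-\gamma')}{t^3}\sum_x\int_0^{3t}\!\!\int_0^{3t}\E\big[\zeta^\eta\,X^1_s(x)X^2_s(x)\,Y^1_{s'}(x)Y^2_{s'}(x)\big]\,ds\,ds',\qquad\zeta=\frac{\langle\bar X_s,\bar Y_{s'}\rangle}t.
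\end{equation}
Mark the objects that belong to $Y$ by a tilde. For every $\theta>0$ we have $\zeta^\eta\leq\theta^\eta+\zeta\theta^{\eta-1}$. Take $\theta=\eta^{-2}B_s\tilde B_{s'}$. By independence, \eqref{trunc} and the Cauchy--Schwarz inequality, the expectation in \eqref{double} is at most
$$\eta^{-2\eta}\alpha(s,x)\tilde\alpha(s',x)+C\eta^{2-2\eta}\big(1+\|F^\eta_{s,x}\|_{(t)}\big)\big(m^Y(s',x)+\|\tilde F^\eta_{s',x}\|_{(t)}\big).$$
Here we used $P_s\bar X_0=1$ and $\|P_{s'}\bar Y_0\|_{(t)}\leq C$. Now apply Lemma~\ref{Lbar}, with the supremum for $X$ and the sum for $Y$. The two factors $1/\eta$ cancel against $\eta^2$, and $\eta^{-2\eta}$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pkey}]
Call $\gamma'\in[0,\gamma_0]$ \emph{good} if, for all sufficiently small $\eta$, \eqref{G} holds for all $t\geq1$ and all rates up to $\gamma'$, with the constant of Lemma~\ref{Lgrowth}. The rate $0$ is good. Suppose that $\gamma'$ is good. It suffices to show that $\gamma''=\gamma_0\wedge(\gamma'+\kappa_0/(4C_1))$ is good.

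For some $\eta'>0$ we have $\sup_t\CE^{\gamma'}_{2+\eta'}(t,3t)<\infty$. For $\eta\leq\eta'$, convexity in the exponent gives $x^{2+\eta}-x^2\leq(\eta/\eta')(x^{2+\eta'}-x^2)$. Hence, for all sufficiently small $\eta$,
\begin{equation}\label{restart}
\eta+\CE^{\gamma'}_p(t,u)-\CE^{\gamma'}_2(t,u)\leq\kappa_0/4,\qquad t\geq1,\ u\leq3t.
\end{equation}
Fix such an $\eta$ and $T\geq1$. Let $\gamma\in[\gamma',\gamma'']$, and suppose that $\kappa^\gamma(T)\leq\kappa_0$. The function $(x^p-x^2)_+$ is convex and exceeds $x^p-x^2$ by at most $\eta$. Since the total mass is a martingale, for $t\leq T$ we get
$$\CE^\gamma_p(t,2t)-\CE^\gamma_2(t,2t)\leq\eta+\frac1t\int_{2t}^{3t}\big(\CE^\gamma_p(t,u)-\CE^\gamma_2(t,u)\big)du\leq\frac{\kappa_0}4+C_1(\gamma-\gamma')\leq\frac{\kappa_0}2.$$
The second inequality uses Lemmas~\ref{Lgrowth} and~\ref{Lincr}, \eqref{restart} and $\CE_2^\gamma\geq\CE_2^{\gamma'}$.

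Thus $\gamma\mapsto\kappa^\gamma(T)$ takes no value in $(\kappa_0/2,\kappa_0]$ on $[\gamma',\gamma'']$. It starts below $\kappa_0/2$. It is continuous, by Lemma~\ref{Ldual} and the moment bounds of Section~\ref{S2.2}. Hence it is at most $\kappa_0/2$ on the whole interval. As $T$ was arbitrary, Lemma~\ref{Lgrowth} shows that $\gamma''$ is good.
\end{proof}

From now on, $\eta$ is fixed as in Proposition~\ref{Pkey}, and constants may depend on it.

\begin{lemma}\label{Lcons}
Let $t\geq1$, $\bar X_0\leq Kt\psi_t$ and $s\leq t$. Let $g\geq0$ have finite support. Then
\begin{align}
\E\big[\langle X^1_sX^2_s,g\rangle^q\big]&\leq Ct^{q-1}\|g\|_q^q,\label{coll}\\
\E\big[X^1_s(x)X^2_s(x)\log(1+\langle\bar X_s,g\rangle)\big]&\leq C+m(s,x)\log\lambda,\label{logup}
\end{align}
where $\lambda=1+\|g\|_1+\int_0^s(t/r)^\beta P_{2r}g(x)\,dr$.
\end{lemma}
\begin{proof}
The martingale $M_u=\langle\Pi_u(s,\cdot),g\rangle$ ends at $\langle X^1_sX^2_s,g\rangle$. H\"older's inequality gives $M_0^q\leq Ct^{q-1}\|g\|_q^q$. With $r=s-u$,
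$$d\langle M\rangle_u\leq\gamma\sum_zX^1_u(z)X^2_u(z)\big[P_r(g\,P_r\bar X_u)(z)\big]^2du.$$
For each dyadic $\rho\in[1,2t]$, tile $\Z^2$ by squares of side $\lceil\sqrt\rho\,\rceil$ and choose a point $y$ in each square. Put $\xi^{\rho,y}_u=\langle\bar X_u,P_{s-u}\psi_\rho(\cdot-y)\rangle$. Let $\rho\leq1+r<2\rho$. For $z$ in the square of $y$, \eqref{K1} and \eqref{K3} give
$$P_r(g\,P_r\bar X_u)(z)\leq C(\psi_\rho*g)(y)\,\xi^{\rho,y}_u.$$
The sum of $\gamma X^1_u(z)X^2_u(z)\,du$ over this square is at most $C\rho^2d\langle\xi^{\rho,y}\rangle_u$. Therefore
$$\langle M\rangle_s\leq C\sum_{\rho,y}\rho^2(\psi_\rho*g)(y)^2\,\sup_u(\xi^{\rho,y}_u)^2\,\langle\xi^{\rho,y}\rangle_s.$$
The power $q/2$ is subadditive. By BDG, Cauchy--Schwarz and \eqref{Smom} with $2t$ in place of $t$,
$$\E|M_s-M_0|^q\leq C\sum_{\rho,y}\rho^q(\psi_\rho*g)(y)^q\,\E[(\xi^{\rho,y}_s)^p]\leq C\|g\|_q^q\sum_\rho\rho^{q-1}(t/\rho)^{b\eta}.$$
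Here we used $\sum_y(\psi_\rho*g)(y)^q\leq C\rho^{-1}\|g\|_q^q$. Since $q-1=\eta/2>b\eta$, this proves \eqref{coll}.

For \eqref{logup}, use
$$\log(1+\langle\bar X_s,g\rangle)\leq\log\lambda+\eta^{-1}B_s^\eta+\frac{1+\langle\bar X_s,g\rangle}{\lambda B_s}.$$
The second term contributes at most $C$ by Lemma~\ref{Lbar}. So does the third, by \eqref{trunc} with $\vartheta=0$, because $m$ is bounded.
\end{proof}

\subsection{Tightness Arguments}
Tightness holds without any restriction on the rates. For $\gamma_N<\infty$ let
$$\Lambda^N(dt,dx)=\gamma_NN^{-2}\sum_{y\in\Z^2}X^{(N),1}_{N^2t}(y)X^{(N),2}_{N^2t}(y)\,\delta_{y/N}(dx)\,dt.$$
We write $P^N_t$ for the rescaled lattice semigroup. Its kernel, with respect to $N^{-2}$ times counting measure on $N^{-1}\Z^2$, is $\hk^N_t(x)=N^2\hk_{N^2t}(Nx)$.

\begin{lemma}\label{Ltight}
Assume \eqref{init}. For any finite rates $\gamma_N$, the sequence $(X^N,\Lambda^N)$ is tight in $C([0,\infty),\CM^3)$, and every limit point is a conformal pair. If $\gamma_N\to\gamma<\infty$, every limit point has rate at most $\gamma$.
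\end{lemma}
\begin{proof}
By Doob's inequality, in proving tightness we may switch off at mass $K$. We verify the criterion of Aldous \cite{Ald} for $A_t=\Lambda^N_t(\R^2)$. Let $\tau\leq T$ be a stopping time, and let $N^{-2}\leq\delta\leq1/2$. In this proof, $dx$ is the lattice measure just described.

Apply Lemma~\ref{LA}(b), conditionally on $\CF_\tau$, to $P^N_{\tau+2\delta-s}X^N_s(x)$ for $s\in[\tau,\tau+\delta]$. Write $(U,V)$ for the initial value of this pair and $R$ for its modulus. The modulus never exceeds $CK/\delta$. Integrating over $x$, we get
\begin{align*}
\E[A_{\tau+\delta}-A_\tau\mid\CF_\tau]&\leq C\delta\int UV\Big(1+\log\frac{CK}{\delta R}\Big)dx\leq C\delta^{1/2}\int UVR^{-1/2}\,dx\\
&\leq C\big(\delta\,\langle X^{N,1}_\tau,P^N_{4\delta}X^{N,2}_\tau\rangle\big)^{1/2}.
\end{align*}
The last step uses Cauchy--Schwarz and $\int UVR^{-1}dx\leq K$. Treating $|x|\leq\delta^{1/4}$ and $|x|>\delta^{1/4}$ separately, \eqref{K0} gives
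$$\delta\,\hk^N_{4\delta}(x)\leq\frac C{\log(1/\delta)}\int_0^1\hk^N_{2r}(x)\,dr+C\delta.$$
By optional stopping for $\Pi$ and by \eqref{init},
$$\E\int_0^1\langle X^{N,1}_\tau,P^N_{2r}X^{N,2}_\tau\rangle\,dr\leq\int_0^{T+1}\langle X^{N,1}_0,P^N_{2t}X^{N,2}_0\rangle\,dt\leq C.$$
Hence $\E[A_{\tau+\delta}-A_\tau]\leq C(\log(1/\delta))^{-1/2}$, and the processes $A$ are tight. For $\phi\in C_b^\infty$, it follows that $\langle\Lambda^N_\cdot,\phi\rangle$ is tight. By \cite[Theorem VI.4.13]{JS}, so is $\langle X^{N,i}_\cdot,\phi\rangle$.

Let $\chi$ be smooth with $\1_{\{|x|\geq2\}}\leq\chi\leq\1_{\{|x|\geq1\}}$. Then $\langle\bar X^N_t,\chi(\cdot/n)+Cn^{-2}(T-t)\rangle$ is a nonnegative supermartingale on $[0,T]$. Its initial value is small for large $n$, uniformly in $N$. So its supremum and its bracket are small in probability. This gives compact containment for $X^N$ and $\Lambda^N$, and tightness follows from \cite[Theorem II.4.1]{Per}.

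Weak limits of continuous local martingales are local martingales \cite[Corollary IX.1.19]{JS}. Thus every limit point is a conformal pair for the filtration generated by $(X,\Lambda)$. The lattice processes satisfy the lattice version of \eqref{rate} with $\gamma_N$. The last assertion follows from this, the local limit theorem and Fatou's lemma.
\end{proof}

\subsection{Proof of Convergence}\label{S2.5}
We need a continuum substitute for Lemma~\ref{Ldual}. It is a discrete form of the duality argument in \cite[Section 4.4]{EK}. Let $X$ and $Y$ be independent conformal pairs in the plane, whose total masses have a moment of order $p>2$. Let $0\leq s_0<T$, $\delta>0$ and $\ve=(T-s_0)/n$. Put
$$Z(s,t)=X_s\circ P_{T+\delta-s-t}Y_t,\qquad u_j=s_0+j\ve,\qquad v_j=T-\ve-u_j,\qquad0\leq j<n.$$
Then $Z$ is a martingale in each variable. Let $f=e^{-z}$, or let $f$ be analytic with $f''=\log(1+z)$. Define
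\begin{align*}
D^X_j&=\int_{u_j}^{u_j+\ve}\!\!\int f''(Z(s,v_j))\,\Pi^Y_{v_j}(T+\delta-s,x)\,\Lambda^X(ds,dx),\\
D^Y_j&=\int_{v_j}^{v_j+\ve}\!\!\int f''(Z(u_j,t))\,\Pi^X_{u_j}(T+\delta-t,x)\,\Lambda^Y(dt,dx).
\end{align*}
The differences $f(Z(u_j+\ve,v_j))-f(Z(u_j,v_j+\ve))$ telescope. Apply It\^o's formula in each variable, starting at $(u_j,v_j)$. For bounded $\CF^X_{s_0}$-measurable $G$, this gives
\begin{equation}\label{stair}
\E\big[G\big(f(Z(T,0))-f(Z(s_0,T-s_0))\big)\big]=4\sum_{j=0}^{n-1}\E\big[G(D^X_j-D^Y_j)\big].
\end{equation}

Laws will be identified by the next lemma.

\begin{lemma}\label{Ldet}
Let $X$ be a continuous $\CM^2$-valued process. Suppose that, for all $s<t$ and all nonnegative $\phi\in(C_c^\infty)^2$, there are bounded measurable functions $\Psi_n$ such that $\Psi_n(X_s)\to\E[e^{-X_t\circ\phi}\mid\CF_s]$ in $L^1$. Then $X$ is Markov, and its law is determined by $X_0$ and these functions.
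\end{lemma}
\begin{proof}
The functions $\mu\mapsto e^{-\mu\circ\phi}$ are closed under products and complex conjugation, and they generate the Borel $\sigma$-field of $\CM^2$. Hence they determine finite measures. This gives the Markov property. It also gives the finite dimensional distributions, by induction on the number of times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $Y$ be a limit point provided by Lemma~\ref{Ltight}. We use the lattice estimates with $\gamma_0=\gamma$ and $t=N^2T$. The initial states are bounded by $Kt\psi_t$ for some $K$ independent of $N$. By duality with the flat process, the $p$th moment of the total mass at time $t$ is at most $3(Kt)^p\CE^\gamma_p(t,t)$. So the rescaled total masses are bounded in $L^p$, and $\Lambda^N_T(\R^2)$ is bounded in $L^q$. By uniform integrability, $Y$ has rate $\gamma$. The bounds \eqref{reg} follow by Fatou's lemma from this moment bound, from \eqref{Smom} and \eqref{K2}, and from \eqref{coll} and Minkowski's inequality. The last bound extends from $g\in C_c^+$ by monotone convergence.

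It remains to prove the uniqueness statement, which also gives convergence of the full sequence. Let $X$ have rate $\gamma$, a smooth compactly supported initial state, and the bounds \eqref{reg}. For each test pair $\phi$, fix one limit point $Y$ with $Y_0=\phi$, independent of $X$. Use \eqref{stair} with $f=e^{-z}$, $|G|\leq1$ and $\delta<\ve$.

In $D^X_j$, replace $f''(Z(s,v_j))$ by $f''(Z(u_j,v_j))$. On $\mathcal C$ we have $|e^{-z}-e^{-z'}|\leq2|z-z'|^\eta$. By H\"older's inequality and BDG, the mean error is therefore at most $C\,\E[Q^q]$, where
$$Q=\int_{u_j}^{u_j+\ve}\!\!\int\big(P_{T+\delta-s-v_j}\bar Y_{v_j}(x)\big)^2\Lambda^X(ds,dx).$$
Use the third bound in \eqref{reg} for $X$, conditionally on $Y$, and then the second bound for $Y$:
$$\E[Q^q]\leq C\Big(\int_0^\ve\E\big[\|P_{r+\delta}\bar Y_{v_j}\|_p^p\big]^{1/q}dr\Big)^q\leq C\ve^{q-b\eta}=C\ve^{1+\eta(1/2-b)}.$$
The same estimate applies to $D^Y_j$.

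After these replacements, condition on $\CF^X_{u_j}\vee\CF^Y_{v_j}$ and use \eqref{rate}. Both terms become
$$\gamma f''(Z(u_j,v_j))\iint\Pi^X_{u_j}(s,x)\,\Pi^Y_{v_j}(T+\delta-s,x)\,dx\,ds.$$
In the first, $s$ ranges over $[u_j,u_j+\ve]$. In the second, this interval is shifted by $\delta$. Since $\int m^Xm^Ydx$ is bounded, the difference has $L^1$ norm at most $C\delta$. Summing over $j$,
$$\big|\E\big[G\big(e^{-X_T\circ P_\delta\phi}-e^{-X_{s_0}\circ P_\delta Y_{T-s_0}}\big)\big]\big|\leq C\ve^{\eta(1/2-b)}+C\delta/\ve,$$
uniformly in $G$. Let $\delta\to0$ and then $\ve\to0$. Lemma~\ref{Ldet} now applies with $\Psi_n(\mu)=\E[\exp(-\mu\circ P_{1/n}Y_{T-s_0})]$.
\end{proof}

We record one more property of $Y$. Put
$$\CG_\beta g=\int_0^1r^{-\beta}P_rg\,dr.$$
Let $\beta\in(\gamma/16,1/2)$. Let $g,v\geq0$ be lower semicontinuous on $(0,T)\times\R^2$, with $\|g_t\|_1\leq K$ for $g_t=g(t,\cdot)$. Then
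\begin{equation}\label{Yup}
\E\int\log(1+\langle\bar Y_t,g_t\rangle)\,v(t,x)\,\Lambda^Y(dt,dx)\leq\iint v(t,x)\Big[\gamma m^Y(t,x)\log(1+\CG_\beta g_t(x))+C\Big]dx\,dt,
\end{equation}
where $C$ does not depend on $g$ or $v$. For $g,v\in C_c^+$, this follows from \eqref{logup} by rescaling and Fatou's lemma. The general case follows by monotone convergence.

\section{Proof of Theorem~\ref{T4}}\label{S3}
Two reductions are used throughout this section. First, under a regular conditional law given $\CF_s$, a conformal pair shifted by $s$ is again a conformal pair. So an upper bound in \eqref{rate} for all conformal pairs need only be checked at $s=0$. Second, by monotone convergence we may switch off at mass $K$. From now on, $X$ is a conformal pair with $\Sigma\leq K$.

We begin with the case $d\geq3$ and a first bound in the plane. The function $\Phi$ is defined in Lemma~\ref{LA}.

\begin{lemma}\label{L16}
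If $d\geq3$, then $\Lambda=0$. Let $d=2$ and $0<s_0<T$. Let $w\geq0$ be bounded, integrable and continuous on $(s_0,T)\times\R^2$, and zero elsewhere. Then
\begin{equation}\label{entropy}
\lim_{\ve\downarrow0}\frac1{\log(1/\ve)}\iint w(t,x)\,\E\,\Phi(P_\ve X_{t-\ve}(x))\,dx\,dt=\frac{\E\Lambda(w)}{16}\leq\iint wm.
\end{equation}
\end{lemma}
\begin{proof}
Take such a $w$ in dimension $d\geq2$. By Lemma~\ref{LA}(b) and $\hk_r^2=(4\pi r)^{-d/2}\hk_{r/2}$, the double integral on the left equals
$$\iint w\,\Phi(P_tX_0)+\frac\pi4\,\E\Lambda(w_\ve),\qquad w_\ve(s,y)=\int_\ve^\infty(4\pi r)^{-d/2}\,P_{r/2}w(s+r,\cdot)(y)\,dr.$$
The first term is finite and does not depend on $\ve$. Since $P_\ve\bar X\leq K\ve^{-d/2}$, the same double integral is at most $(1+\log(K\ve^{-d/2}))\iint wm$.

If $d\geq3$, then $w_\ve/\log(1/\ve)\to\infty$ on $\{w>0\}$. Fatou's lemma gives $\E\Lambda(\{w>0\})=0$. If $d=2$, then $w_\ve/\log(1/\ve)\to w/(4\pi)$ boundedly, except at $s=s_0$. This time is not charged by $\Lambda$, and \eqref{entropy} follows.
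\end{proof}

Let $d=2$. Let $\Gamma$ be the smallest number such that every conformal pair has rate at most $\Gamma$. By Lemma~\ref{L16}, $\Gamma\leq16$. We assume that $\Gamma>8$ and derive a contradiction.

Fix $\gamma\in(0,8)$ and put $a=\gamma/16$. Let $Y$ be the process of Theorem~\ref{T3}, independent of $X$, with $Y_0=(\phi,\phi)$ for some nonzero $\phi\geq0$ in $C_c^\infty$. The function $m^Y(t,x)=(P_t\phi(x))^2$ is bounded and Lipschitz. Fix $0<s_0<T$ and put
\begin{equation}\label{weight}
w(s,x)=\1_{(s_0,T)}(s)\,m^Y(T-s,x),\qquad\ve=\frac{T-s_0}n,\qquad k=\log\frac1\ve.
\end{equation}
We will let $n\to\infty$, and constants do not depend on $n$.

For a measure $\mu$ of mass at most $K$, define
$$\CV(\mu,x)=\log\Big(1+\sup_{\ve\leq r\leq1}r^{-a}\mu(\ball(x,\sqrt r))\Big)\in[0,ak+C].$$
Splitting the heat kernel at distance $\sqrt{2kr}$ gives
\begin{equation}\label{V1}
P_r\mu(x)\leq Ck\,r^{a-1}e^{\CV(\mu,x)},\qquad\ve\leq r\leq2.
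\end{equation}
For $a\leq\beta<1/2$ and $\ve\leq r\leq3\ve$, we have
\begin{equation}\label{V2}
\CV(\mu,x)-C\leq\log(1+\CG_\beta P_r\mu(x))\leq\CV(\mu,x)+(\beta-a)k+C\log k.
\end{equation}
The upper bound follows from \eqref{V1} and $\int_0^1u^{-\beta}(u+\ve)^{a-1}du\leq Ck\ve^{a-\beta}$. For the lower bound, let $\rho\in[\ve,1]$ and restrict the integral defining $\CG_\beta$ to $u\in[\rho/2,\rho]$. There $P_{u+r}\mu(x)\geq c\rho^{-1}\mu(\ball(x,\sqrt\rho))$.

By \eqref{Yup} and \eqref{V2}, $\CV(\mu,x)$ is essentially an upper bound for the logarithm of the pairing of $\mu$ with $Y$, given a collision at $x$. The next lemma is the matching lower bound.

\begin{lemma}\label{Llow}
Let $0\leq v<t\leq T+1$ with $t-v\in[\ve,2\ve]$. Uniformly in $x$, and in $\mu$ of mass at most $K$,
$$\E\big[\Pi^Y_v(t,x)\log(1+\langle\mu,P_{t-v}\bar Y_v\rangle)\big]\geq m^Y(t,x)\,\CV(\mu,x)-Ck^{2/3}-C\log^+(1/t).$$
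\end{lemma}
\begin{proof}
Choose $r\in[2\ve,1]$ such that $\mu_r=\mu(\ball(x,\sqrt r))$ satisfies $\CV(\mu,x)\leq\log^+(r^{-a}\mu_r)+C$. If $r>t$ or $r^{-a}\mu_r\leq1$, then $\CV(\mu,x)\leq C+\log^+(1/t)$, and there is nothing to prove. Otherwise put
$$\Pi=\Pi^Y_{t-r}(t,x),\qquad R=|P_rY_{t-r}(x)|,\qquad\zeta=\langle\mu,P_r\bar Y_{t-r}\rangle.$$
By Lemma~\ref{LA}(e), the left side of the claim is at least $\E[\Pi\log(1+\zeta)]-C$.

Let $A=k^{2/3}$. For $|y-x|\leq\sqrt r$ and all $z$,
$$\hk_r(x-z)\leq e^{A+1}\hk_r(y-z)+\ve^{-1}e^{-A^2/2}.$$
Indeed, the first term suffices if $|z-x|\leq A\sqrt r$, and the second suffices otherwise. Hence
$$\mu_rR\leq e^{A+1}(1+\zeta)(1+\zeta'),\qquad\zeta'=K\ve^{-1}e^{-A^2/2}\langle\bar Y_{t-r},1\rangle.$$
By the first bound in \eqref{reg}, $\E[\Pi\log(1+\zeta')]\leq C\ve^{-3}e^{-\eta A^2/2}\leq C$. By Lemma~\ref{LA}(b), and since $m^Y$ is Lipschitz,
$$\E[\Pi\log R]\geq\frac{\pi\gamma}4\int_r^t\frac{P_{u/2}m^Y(t-u,\cdot)(x)}{4\pi u}\,du-C\geq a\,m^Y(t,x)\log\frac tr-C.$$
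Together with $\E\Pi=m^Y(t,x)$, these estimates prove the lemma.
\end{proof}

Let $u(s)$ be the point of $s_0+\ve\Z$ with $s-u(s)\in[\ve,2\ve)$. We compare the two quantities
\begin{align*}
\CI&=\E\iint w(s,x)\,\CV(\bar X_{u(s)},x)\,\Pi^X_{u(s)}(s,x)\,dx\,ds,\\
\CJ&=\E\int w(s,x)\,\CV(\bar X_s,x)\,\Lambda^X(ds,dx).
\end{align*}
Write $\mathsf m=\iint w\,m^X$ and $\E\Lambda^X(w)=\varrho\,\mathsf m$. If $\mathsf m=0$, then $\E\Lambda^X(w)=0$ by Lemma~\ref{L16}. So we may assume that $\mathsf m>0$.

\medskip
\textbf{Claim (i): $\CJ\leq\gamma\CI+o(k)$.}

\smallskip
Use \eqref{stair} with $\delta=\ve$, $G=1$ and $f''=\log(1+z)$. On $\mathcal C$,
$$0\leq\log(1+\Re z)\leq\Re f''(z)\leq\log(1+\Re z)+1.$$
By It\^o's formula, $\Re\E f(Z(s_0,t))$ is therefore increasing in $t$. The variables $Z(T,0)$ and $Z(s_0,0)$ are bounded uniformly in $n$. Hence
$$\sum_j\Re\E D^X_j\leq\sum_j\Re\E D^Y_j+C.$$
On the left, condition on $X$ and apply Lemma~\ref{Llow} with $\mu=\bar X_s$, $v=v_j$ and $t=T+\ve-s$. We know that $\E\Lambda^X\leq16\,m^X$, and $\int m^X(s,x)\,dx$ is bounded for $s\geq s_0$. So the error terms integrate to $o(k)$, and the left side is at least $\CJ-o(k)$.

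On the right, condition on $X$ and substitute $s=T+\ve-t$, so that $u_j=u(s)$. Apply \eqref{Yup} with $g_t=P_{s-u(s)}\bar X_{u(s)}$ and $v(t,x)=\Pi^X_{u(s)}(s,x)$, both set to zero at the grid times. Then use \eqref{V2}. The weight that appears is $m^Y(t,x)=w(s-\ve,x)$. Replacing it by $w(s,x)$ costs $o(k)$, because $\CV\leq Ck$ and $\E\Pi^X=m^X$. So the right side is at most
$$\gamma\CI+\gamma(\beta-a)k\,\mathsf m+o(k).$$
Since $\beta>a$ is arbitrary, the claim follows.

\medskip
\textbf{Claim (ii): $ak\varrho\,\mathsf m-\CJ\leq\Gamma(ak\,\mathsf m-\CI)+o(k)$.}

\smallskip
With $\ell$ from Lemma~\ref{LA}(e), put
$$H_u(s,x)=\ell\big(\CG_aP_{\ve+s-u}X_u(x)\big),\qquad s-2\ve\leq u\leq s.$$
By \eqref{V2}, $|H_u(s,x)-\CV(\bar X_u,x)|\leq C\log k$. In particular, $0\leq H\leq\bar H:=ak+C\log k$. For $h<\ve$, let $s_h$ be the last multiple of $h$ before $s$. Then
\begin{align*}
\E\int w\,(\bar H-H_{s_h})\,d\Lambda^X&\leq\Gamma\iint w\,\E\big[(\bar H-H_{s_h})\Pi^X_{s_h}\big]\,dx\,ds\\
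&\leq\Gamma\iint w\,\E\big[(\bar H-H_{u(s)})\Pi^X_{u(s)}\big]\,dx\,ds.
\end{align*}
The first inequality holds because $X$ has rate at most $\Gamma$ and the integrand is nonnegative and $\CF_{s_h}$-measurable. The second is Lemma~\ref{LA}(e). As $h\to0$, we have $H_{s_h}\to H_s$ boundedly, since $X$ is continuous. This proves the claim.

\medskip
\textbf{Claim (iii): $\CI\geq(\varrho/16+a-1)\,k\,\mathsf m-o(k)$.}

\smallskip
Write $u=u(s)$. By \eqref{V1},
$$\CV(\bar X_u,x)\geq\log P_{s-u}\bar X_u(x)-(1-a)k-C\log k.$$
By Lemma~\ref{LA}(b),
$$\E\big[\Pi^X_u(s,x)\log P_{s-u}\bar X_u(x)\big]+m^X(s,x)\geq\E\,\Phi(P_{s-u}X_u(x))\geq\E\,\Phi(P_{2\ve}X_{s-2\ve}(x)).$$
The claim now follows from \eqref{entropy}.

\begin{proof}[Proof of Theorem~\ref{T4}]
Only the plane remains. Claims (i) and (ii) give $(\Gamma-\gamma)\CI\leq a(\Gamma-\varrho)k\,\mathsf m+o(k)$. Insert Claim (iii), divide by $k\,\mathsf m$ and let $n\to\infty$. We obtain
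$$(\Gamma-\gamma)(\varrho+\gamma-16)\leq\gamma(\Gamma-\varrho),\qquad\text{that is,}\qquad\varrho\leq16-\frac{\gamma(16-\gamma)}\Gamma.$$
The weight $w$ does not depend on $\gamma$. Letting $\gamma\uparrow8$ gives
$$\E\Lambda^X(w)\leq\Big(16-\frac{64}\Gamma\Big)\iint w\,m^X$$
for every $w$ of the form \eqref{weight}.

Take $T=s_0+h$, and replace $\phi$ by $\phi((\cdot-x_0)/\sqrt h)$. After normalization, these weights form an approximate identity in space and time as $h\to0$. Integrate the last inequality over $(s_0,x_0)$ against a function in $C_c^+((0,\infty)\times\R^2)$, and let $h\to0$. By Fatou's lemma, the inequality holds for that function as well.

So every conformal pair has rate at most $16-64/\Gamma$. By minimality, $\Gamma\leq16-64/\Gamma$. This says that $(\Gamma-8)^2\leq0$, which contradicts $\Gamma>8$.
\end{proof}

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}\label{S4}
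We first relate \eqref{rate} to the collision local time.

\begin{lemma}\label{Lclt}
Let $X$ be a conformal pair in the plane.
\begin{itemize}
\item[(i)] If $X$ has rate $\gamma$ and $X_0$ has finite energy, then $X$ solves $(\mathrm{MP})_\gamma$ and $\E\Lambda_t(\R^2)<\infty$.
\item[(ii)] If $X$ has rate at most $\gamma$ and $L$ exists, then $\Lambda_t\leq\gamma L_t$.
\end{itemize}
\end{lemma}
\begin{proof}
We use Meyer's approximate Laplacians \cite[Chapter VII]{Mey}. If $A$ is continuous, adapted, increasing and integrable, with $A_0=0$, then
$$\frac1\delta\int_0^t\E[A_{s+\delta}-A_s\mid\CF_s]\,ds\longrightarrow A_t\quad\text{in }L^1\text{ as }\delta\downarrow0.$$
Let $A_t=\langle\Lambda_t,\phi\rangle$ with $\phi\in C_c^+$. In case (i), finite energy gives $\int_0^t\int m<\infty$, so $\Lambda_t(\R^2)$ is integrable. By \eqref{rate}, the left side above is $\gamma$ times the approximation that defines $\langle L_t,\phi\rangle$. In case (ii), apply the same fact to $A\wedge n$ and let $n\to\infty$.
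\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
\textbf{Finite rates.} Suppose that all $\gamma_N$ are finite. By Lemma~\ref{Ltight} and Theorem~\ref{T4}, any limit point $X$ is a conformal pair with rate at most $\gamma^*$. By \eqref{init}, $X_0$ has finite energy. So the total mass of $X$ is a square integrable martingale, and $\E\Pi_s^X=m^X$.

Fix $0<\gamma'<\gamma^*$, $0\leq s<t$, $\ve\in(0,t-s)$ and a nonnegative $\phi\in(C_c^\infty)^2$. Let $Y^N$ be the rescaled MCB($\gamma'$) started from $\phi(\cdot/N)$, independent of $X^N$. Let $Y$ be its limit from Theorem~\ref{T3}. Put
$$Z^N_1=X^N_t\circ\phi,\qquad Z^N_0=X^N_s\circ P^N_\ve Y^N_{t-s-\ve}.$$
Define $Z_1$ and $Z_0$ in the same way from $X$ and $Y$. Let $G\in[0,1]$ be a continuous functional of the path of $(X^N,\Lambda^N)$ up to time $s$.

Apply Lemma~\ref{Ldual} on the time interval $[s+\ve,t]$ with the rates $\gamma_N$ and $\gamma'$. Then apply it on $[s,s+\ve]$ with the rates $\gamma_N$ and $0$. For large $N$ we have $\gamma_N\geq\gamma'$, and so
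$$\E\big[G(f(Z^N_1)-f(Z^N_0))\big]=\int_{\mathcal C}f''\,d\nu^G_N.$$
The measures $\nu^G_N$ do not depend on $f$, and $0\leq\nu^G_N\leq\nu^1_N$. Let $f_\alpha(z)=(1+z)^\alpha$ with $3/2\leq\alpha<2$. On $\mathcal C$ we have $\Re f_\alpha''\geq c|e^{-z}|$, uniformly in $\alpha$. Hence
\begin{equation}\label{order}
\begin{aligned}
0&\leq\Re\E\big[G(f_\alpha(Z^N_1)-f_\alpha(Z^N_0))\big],\\
\big|\E\big[G(e^{-Z^N_1}-e^{-Z^N_0})\big]\big|&\leq C\Re\E\big[f_\alpha(Z^N_1)-f_\alpha(Z^N_0)\big].
\end{aligned}
\end{equation}
By Lemma~\ref{LA}(a) and independence, $Z^N_0$ and $Z^N_1$ are bounded in $L^{\alpha'}$ for every $\alpha'<2$. Thus \eqref{order} passes to the limit $N\to\infty$. The limits $Z_0$ and $Z_1$ are square integrable, so we may then let $\alpha\uparrow2$.

Put $w(u,x)=\1_{(s,t)}(u)\,m^Y(t-u,x)$. By It\^o's formula,
$$\E\big[G\big((1+Z_1)^2-(1+Z_0)^2\big)\big]=8\,\E\Big[G\Big(\Lambda^X(w)-\gamma'\int_{s+\ve}^t\!\int w\,\Pi^X_s\,dx\,du\Big)\Big].$$
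Let $\ve\downarrow0$ and $\gamma'\uparrow\gamma^*$ in the first inequality of \eqref{order}. We get $\E[\Lambda^X(w)\mid\CF_s]\geq\gamma^*\iint w\,\Pi^X_s$. The opposite inequality holds between the measures themselves. Moreover, $w>0$ on $(s,t)\times\R^2$ if both $\phi^i$ are nonzero. So $X$ has rate $\gamma^*$, and it solves $(\mathrm{MP})_{\gamma^*}$ by Lemma~\ref{Lclt}.

The second inequality of \eqref{order} gives
$$\big\|\E[e^{-X_t\circ\phi}\mid\CF_s]-\Psi_{\gamma',\ve}(X_s)\big\|_1\leq C(\gamma^*-\gamma')+C\int_s^{s+\ve}\!\!\int m^X,$$
where $\Psi_{\gamma',\ve}(\mu)=\E[\exp(-\mu\circ P_\ve Y_{t-s-\ve})]$. The right side tends to zero as $\gamma'\uparrow\gamma^*$ and $\ve\downarrow0$. The functions $\Psi_{\gamma',\ve}$ depend neither on the rates $\gamma_N$ nor on the subsequence. By Lemma~\ref{Ldet}, $X$ is Markov and its law depends only on $X_0$ and $\gamma^*$. Hence the full sequence converges.

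\smallskip
\textbf{Infinite rates.} It remains to treat the case where all $\gamma_N$ are infinite. Write $X^{N,g}$ for the rescaled process with rate $g$ and initial state $X^N_0$. By \cite[Theorem 1.5]{KM}, for fixed $N$, $X^{N,g}$ converges in law to $X^{N,\infty}$ as $g\to\infty$. This holds in the Meyer--Zheng topology, that is, for convergence of paths in Lebesgue measure. The state space in \cite{KM} carries a weighted $\ell^1$ norm. Since $\E X_t\leq P_tX_0$ for every rate, the convergence also holds with state space $\CM^2$.

Choose finite rates $g_N\to\infty$ fast enough. The first part of the proof then shows that $X^{N,\infty}$ converges in the Meyer--Zheng topology to the process with rate $8$.

Fix a complete metric on $\CM^2$, and let
$$\omega_{T,\delta}(X)=\sup\{\operatorname{dist}(X_s,X_t):s,t<T,\ |s-t|<\delta\}.$$
Lemma~\ref{Ltight} holds for every sequence of finite rates. Therefore, for every $\theta>0$,
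$$\lim_{\delta\downarrow0}\limsup_{N\to\infty}\sup_{g<\infty}\P\big[\omega_{T,\delta}(X^{N,g})>\theta\big]=0.$$
On c\`adl\`ag paths, $\omega_{T,\delta}$ is lower semicontinuous for convergence in measure. So the same statement holds for $g=\infty$. Convergence in measure together with this asymptotic equicontinuity gives convergence in law for the locally uniform topology, and hence in the Skorokhod space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Part (i) is contained in Theorem~\ref{T2}. For (ii), let $X$ solve $(\mathrm{MP})_\gamma$. If $d\geq3$, then $\Lambda=0$ by Theorem~\ref{T4}. If $d=2$ and $\gamma>8$, then Theorem~\ref{T4} and Lemma~\ref{Lclt}(ii) give $\gamma L_t=\Lambda_t\leq8L_t$, so again $\Lambda=0$. In both cases $L=0$ and $X_t=P_tX_0$. But the collision local time of the heat flow has density $\int_0^tm(s,x)\,ds>0$. This is a contradiction.
\end{proof}

\section*{Appendix A}
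\setcounter{lemma}{0}
\setcounter{equation}{0}
\renewcommand{\thelemma}{A.\arabic{lemma}}
\renewcommand{\theequation}{A.\arabic{equation}}

\begin{lemma}\label{LA}
Let $(U_s,V_s)_{s\leq t}$ be a continuous local martingale in $[0,\infty)^2$ with a deterministic initial value, $\langle U\rangle=\langle V\rangle$ and $\langle U,V\rangle=0$. Put $R=(U^2+V^2)^{1/2}$ and $R^*=\sup_{s\leq t}R_s$.
\begin{itemize}
\item[(a)] For $1\leq\alpha<2$, $\E[(R^*)^\alpha]\leq C_\alpha R_0^\alpha$.
\end{itemize}
Assume now that $\E[(R^*)^p]<\infty$, where $p=2+\eta\in(2,3]$. Then $UV$ is a martingale, and the following hold.
\begin{itemize}
\item[(b)] For $z=u+iv$, let $\Phi(u,v)=\frac12\Im(z^2\log z)+\frac\pi4v^2$. Then $0\leq\Phi(u,v)-uv\log|z|\leq uv$ and
$$\E\,\Phi(U_t,V_t)=\Phi(U_0,V_0)+\frac\pi4\,\E\langle U\rangle_t.$$
\item[(c)] $\E[U_tV_tR_t^\eta]\leq\frac12R_0^p+\frac{\pi\eta}8\E[R_t^p]$.
\item[(d)] $\E[U_tV_t(R^*)^\eta]\leq3\,\E[U_tV_tR_t^\eta]$.
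\item[(e)] Let $\ell(u,v)=\frac12\log((1+u)^2+(1+v)^2)$, so that $|\ell(u,v)-\log(1+u+v)|\leq1$. Let $(U',V')$ be a second pair satisfying the same assumptions. Suppose that $\langle U,U'\rangle$ and $\langle V,V'\rangle$ are nondecreasing and that $\langle U,V'\rangle=\langle V,U'\rangle=0$. Then $UV\ell(U',V')$ is a submartingale.
\end{itemize}
The conditions on the brackets in \textup{(e)} hold for any two pairs of the form \eqref{UV} built from the same process.
\end{lemma}
\begin{proof}
The pair is a time-changed planar Brownian motion. So it avoids the origin unless it starts there, in which case it is constant. Write $z=|z|e^{i\theta}$, and let $h_\alpha=|z|^\alpha\cos(\alpha(\theta-\pi/4))$. This function is harmonic, and $h_2=2uv$.

(a) For $\alpha<\alpha'<2$, $h_{\alpha'}$ is comparable to $|z|^{\alpha'}$ on the quadrant. The maximal inequality for nonnegative local martingales gives $\P[R^*\geq\lambda]\leq C(R_0/\lambda)^{\alpha'}$.

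(b) We have $\Phi=uv\log|z|+\frac12u^2\theta+\frac12v^2(\frac\pi2-\theta)$, with $\theta\leq v/u$ and $\frac\pi2-\theta\leq u/v$. Since $\Delta\Phi=\pi/2$, the identity follows from It\^o's formula.

(c) The cosine is $1$-Lipschitz, so $2uv|z|^\eta\leq h_p+\frac{\pi\eta}4|z|^p$. Moreover, $h_p(U,V)$ is a martingale.

(d) The function $uv/|z|^4$ is nonnegative and harmonic. Optional stopping at the first time at which $R\geq\lambda$ gives
$$\E[U_tV_t;R^*\geq\lambda,R_t<\lambda/2]\leq(\lambda/2)^4\,\E[U_tV_tR_t^{-4};R^*\geq\lambda]\leq\tfrac1{16}\E[U_tV_t;R^*\geq\lambda].$$
Hence $\E[U_tV_t;R^*\geq\lambda]\leq\frac{16}{15}\E[U_tV_t;2R_t\geq\lambda]$. Now integrate against $\eta\lambda^{\eta-1}d\lambda$.

(e) The function $\ell$ is harmonic and increasing in each variable. So the drift of the product is $V\,\partial_u\ell\,d\langle U,U'\rangle+U\,\partial_v\ell\,d\langle V,V'\rangle\geq0$.
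\end{proof}

The heat kernel on $\Z^2$ satisfies $\hk_s(x)\leq\hk_s(0)=(2\pi s)^{-1}+O(s^{-2})$ and
\begin{equation}\label{K0}
\hk_s(x)\leq\frac C{1+s}\Big(1+\frac{|x|^2}{1+s}\Big)^{-4},\qquad\hk_s(x)\geq\frac cs\ \text{ if }s\geq1\vee|x|^2.
\end{equation}
These are standard consequences of the local limit theorem and of tail bounds for the random walk; see \cite[Chapter 2]{LL}.

\begin{lemma}
Let $r\geq1$, $s\leq8r$ and $|z|\leq4\sqrt r$. Then, for all $x,y\in\Z^2$,
\begin{gather}
c\,\psi_r\leq P_s\psi_r\leq C\psi_r,\label{K1}\\
\hk_s(x+z)\leq\frac{Cr}{1+s}\,\psi_r(x).\label{K2}
\end{gather}
If in addition $1+s\geq r$, then
\begin{equation}\label{K3}
\hk_s(x)\leq Cr\,\psi_r(x)^2,\qquad\hk_s(z-x)\,\hk_s(x-y)\leq C\psi_r(x)\psi_r(y).
\end{equation}
\end{lemma}
\begin{proof}
The normalizing constant of $\psi_r$ is of order $1/r$, and $|\Delta\psi_r|\leq C\psi_r/r$. Hence $|\partial_sP_s\psi_r|\leq Cr^{-1}P_s\psi_r$, which gives \eqref{K1}. The other bounds follow from \eqref{K0} and the inequality
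$$1+|y|^2/r\leq2(1+|x|^2/r)(1+|x-y|^2/r).\qedhere$$
\end{proof}

\end{document}
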